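\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\T}{^{\top}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Isotropy of systems of quadratic forms]{On the isotropy of systems of quadratic forms over totally imaginary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

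\begin{document}

\begin{abstract}
We consider arbitrary systems of $r$ quadratic forms over a totally imaginary number field and prove that $24r$ variables always suffice for a common non-trivial zero. The order of magnitude is optimal, and it replaces the quadratic bound of Leep. We also obtain the smooth Hasse principle, over every number field, for semistable systems in more than $4r$ variables.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field, and let $Q=(Q_1,\ldots,Q_r)$ be a system of quadratic forms in $n$ variables over $k$. The system is isotropic if the equations
\[
Q_1(x)=\cdots=Q_r(x)=0
\]
have a solution $x\in k^n\setminus\{0\}$. Denote by $\beta(r;k)$ the largest $n$ for which there is an anisotropic system of $r$ forms. Over a finite field $\beta(r;k)=2r$ by Chevalley's theorem, and over a global function field $\beta(r;k)=4r$ by the Tsen--Lang theory \cite{Lan52}.

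Now let $k$ be a totally imaginary number field. The Hasse--Minkowski theorem gives $\beta(1;k)=4$, and forms in disjoint sets of variables show that $\beta(r;k)\ge 4r$. Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer \cite{CSS87} proved that $\beta(2;k)=8$. For general $r$, Leep \cite{Lee84} showed by induction on the number of forms that
\[
\beta(r;k)\le 2r^2+2r\,.
\]
The analogy with function fields suggests that the true growth is linear. We are not aware of a bound $o(r^2)$ in the literature for any such field.

There are two obstacles to a linear bound. The first one is local. Over a $p$-adic field Heath-Brown \cite{HB10} showed that $4r+1$ variables suffice when the residue field has at least $(2r)^r$ elements. A fixed number field has small residue fields as well, and there the bounds of Martin \cite{Mar97} and Heath-Brown \cite{HB10} are again quadratic in $r$. Moreover, the circle method needs non-singular local zeros.

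The second obstacle is global. The local-global theorems of Birch \cite{Bir62}, Skinner \cite{Ski97}, and Dietmann \cite{Die15} require the forms in the pencil to have rank of order $r^2$. For smooth complete intersections over $\QQ$, Rydin Myerson \cite{RM18} reduced the number of variables to $9r$, and Kim and Yeon \cite{KY26} recently reached $4r+1$. An arbitrary system, however, may contain many forms of small rank. Removing the forms of rank $O(r)$ one at a time can cost of order $r^2$ variables.

In this paper we remove both obstacles and determine the order of magnitude of $\beta(r;k)$.

\begin{thm}\label{main}
Let $k$ be a totally imaginary number field, and let $r\ge1$. Any $r$ quadratic forms over $k$ in at least $24r$ variables have a common non-trivial zero over $k$. Thus
\[
4r\le\beta(r;k)<24r\,.
\]
\end{thm}

\begin{cor}\label{linear}
Let $k$ be as above, and let $s\ge1$. Any $r$ quadratic forms over $k$ in at least $24r+(s-1)(r+1)$ variables vanish on a common subspace of dimension $s$ defined over $k$.
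\end{cor}

The proof goes through a class of systems that allows singularities and forms of small rank. The group $\GL_n\times\GL_r$ acts on systems by changing the variables and taking linear combinations of the forms. A system in characteristic zero is \emph{semistable} if some non-constant homogeneous polynomial invariant of $\SL_n\times\SL_r$ does not vanish at it. We will see that a counterexample to Theorem \ref{main} with the smallest $r$ is semistable. Call a zero \emph{non-singular} if the gradients of the $r$ forms are linearly independent there.

\begin{thm}\label{semi}
Let $k$ be any number field, and let $Q$ be a semistable system of $r$ quadratic forms in $n$ variables over $k$.
\begin{enumerate}[(a)]
\item If $n>4r$ and $Q$ has a non-singular zero over every completion of $k$, then it has a non-singular zero over $k$.
\item If $n\ge24r$, then $Q$ has a non-singular zero over every non-archimedean completion of $k$.
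\end{enumerate}
\end{thm}

For part (a) we follow the scheme of Kim and Yeon \cite{KY26}. The exponential sum is bounded by the height of a lattice, and moments of the height are estimated by the method of Eskin, Margulis, and Mozes \cite{EMM98}. This needs a bound for the measure of certain sublevel sets, which in \cite{KY26} is derived from smoothness. We use a Jacobian computation to bound this measure by the volume of an approximate stabiliser, and semistability bounds that volume.

For part (b) we pass to a minimal model, as in the work of Birch, Lewis, and Murphy \cite{BLM62} and Heath-Brown \cite{HB10}. We then find a non-singular zero of the reduction by showing that a certain product of forms is non-zero modulo the $q$-th powers of the variables. This is the condition in Fedder's criterion for $F$-purity \cite{Fed83}. We verify it using a complex of vector bundles on the pencil, of the kind introduced by Bernstein, Gelfand, and Gelfand \cite{BGG78} and used for complete intersections by Burke and Walker \cite{BW15}. The size of the residue field plays no role.

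In the last section we deduce these statements and the following consequence for smooth varieties.

\begin{cor}\label{smooth}
Let $X\subset\PP^{n-1}$ be a smooth complete intersection of $r$ quadrics over a number field $k$. If $n>4r$, then $X$ satisfies the Hasse principle. If $n\ge24r$, then $X(k)\neq\emptyset$ as soon as $X$ has a point over every real completion of $k$.
\end{cor}

For $k=\QQ$ the first assertion is the theorem of Kim and Yeon. They state the second as a conjecture with $4r+1$ in place of $24r$ \cite[Conjecture 1.1]{KY26}. We do not reach this constant, and we do not determine the exact value of $\beta(r;k)$.

\section{Preliminaries}

Let $Q$ be a system of $r$ forms in $n$ variables over a field $F$. For $a\in F^r$ put $Q_a=\sum a_iQ_i$, and let $B_a=\sum a_iB_i$ be its polar matrix, so that
\[
Q_a(x+y)=Q_a(x)+Q_a(y)+x\T B_ay\,.
\]
By the rank of a form we always mean the rank of its polar matrix. Two systems are equivalent if they lie in one orbit of $\GL_n(F)\times\GL_r(F)$. For a positive rational number $h$ we consider two conditions.

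\begin{itemize}
\item[$(H_h)$] If $U\subseteq F^r$ and $Z\subseteq F^n$ are subspaces such that $Q_a$ vanishes on $Z$ for all $a\in U$, then $\codim Z\ge h\dim U$.
\item[$(W_h)$] If $Q'$ is equivalent to $Q$, and $w_1,\ldots,w_n\ge0$ and $u_1,\ldots,u_r$ are integers such that $u_i\le w_j+w_l$ whenever $x_jx_l$ occurs in $Q'_i$, then $\sum w_j\ge h\sum u_i$.
\end{itemize}

These are versions of slice rank and of Derksen's $G$-stable rank, and the next lemma is the analogue of his comparison and descent results \cite{Der22}. We use Kempf's theorem \cite[Section 4]{Kem78} in the following form. Let a connected reductive group act linearly on a vector space over a perfect field $F$, and let $S$ be an invariant closed subvariety defined over $F$. If the orbit closure of an $F$-point $v$ meets $S$, then there is a one-parameter subgroup $\lambda$ defined over $F$ such that $\lim_{t\to0}\lambda(t)v$ exists and lies in $S$.

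\begin{lem}\label{HW}
Condition $(W_h)$ implies $(H_h)$, and $(H_{2h})$ implies $(W_h)$. If $F$ is perfect, then $(W_h)$ over $F$ implies $(W_h)$ over $\overline F$.
\end{lem}

\begin{proof}
For the first statement choose bases adapted to $U$ and $Z$. Give weight $1$ to the forms in the basis of $U$ and to the coordinates vanishing on $Z$, and weight $0$ to everything else.

For the second statement let $t>0$. The forms $Q_i'$ with $u_i\ge2t$ vanish once we set to zero all $x_j$ with $w_j\ge t$. Hence
\[
\#\{j:w_j\ge t\}\ge2h\,\#\{i:u_i\ge2t\}\,,
\]
and it remains to integrate over $t>0$.

For the last statement write $h=h_1/h_2$ with positive integers $h_1,h_2$. Let $\GL_n\times\GL_r$ act on triples consisting of a system, an $n$-tuple of linear forms, and a scalar. On the scalar it acts by the character which takes the value $t^{h_1\sum u_i-h_2\sum w_j}$ on the transformation $x_j\mapsto t^{w_j}x_j$, $Q_i\mapsto t^{-u_i}Q_i$. Put $v=(Q,(x_1,\ldots,x_n),1)$, and let $S$ be the locus where the scalar is zero. Then $(W_h)$ fails over a field exactly when some one-parameter subgroup over that field takes $v$ to a limit in $S$. Now apply Kempf's theorem.
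\end{proof}

In characteristic zero the ring of invariants of $\SL_n\times\SL_r$ is defined over $\QQ$, so semistability is preserved by all embeddings of fields. If $\Delta$ is a homogeneous invariant of degree $e$, then factoring out scalar matrices gives
\begin{equation}\label{transform}
|\Delta(g'\cdot Q\circ g)|=|\det g|^{2e/n}\,|\det g'|^{e/r}\,|\Delta(Q)|
\end{equation}
for $(g,g')\in\GL_n\times\GL_r$ and any absolute value.

\begin{lem}\label{Hsemi}
In characteristic zero, a system satisfying $(H_{n/r})$ is semistable.
\end{lem}

\begin{proof}
By Lemma \ref{HW} the system satisfies $(W_{n/2r})$ over $\overline F$. Suppose it is not semistable. The Hilbert--Mumford criterion gives an equivalent system over $\overline F$ and integers with $\sum w_j=\sum u_i=0$ such that $u_i<w_j+w_l$ for all monomials that occur. For a large integer $c$ the weights $w_j+c$ and $u_i+2c+1$ violate $(W_{n/2r})$.
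\end{proof}

The direct sum of several systems is obtained by writing them in disjoint sets of variables. We write $\|\cdot\|$ for the Frobenius norm, and $e_1,\ldots,e_r$ for the standard basis.

\begin{lem}\label{KN}
Over $\CC$, a direct sum of semistable systems with the same $n$ and $r$ is semistable. Moreover, if $Q$ is semistable, there is $c>0$ such that
\[
\max_i\|G_2B_{G_3e_i}G_1\|\ge c\,|\det G_1\det G_2|^{1/n}\,|\det G_3|^{1/r}
\]
for all $G_1,G_2\in\GL_n(\CC)$ and $G_3\in\GL_r(\CC)$.
\end{lem}

\begin{proof}
By the theorem of Kempf and Ness \cite{KN79}, a vector has minimal norm in its orbit exactly when it is a critical point of the norm on the orbit. For the squared norm $\sum\|B_i\|^2$ this means that the matrices $\sum B_iB_i^*$ and $(\tr B_iB_j^*)_{i,j}$ are scalar. Call such a system balanced. A system is semistable exactly when its orbit closure avoids $0$, that is, when this closure contains a non-zero balanced system. A direct sum of balanced systems of the same format, rescaled to have equal norms, is balanced. This gives the first statement.

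If $Q$ is balanced, then $\sum B_i^*B_i$ is also scalar, because the $B_i$ are symmetric. So $Q$ has minimal norm in its orbit under the larger group $\SL_n\times\SL_n\times\SL_r$ acting on $r$-tuples of matrices. It follows that a semistable system is semistable for this group as well. Its orbit is therefore bounded away from $0$, and the inequality follows by homogeneity.
\end{proof}

\section{Zeros of semistable systems}

\subsection{Finite fields}

In this subsection $p$ is any prime and $F=\overline{\FF}_p$. For a power $q$ of $p$, let $\fm^{[q]}$ be the ideal generated by the $q$-th powers of the variables. It is invariant under linear changes of variables. We start with a tangent space argument of Heath-Brown \cite{HB10}.

\begin{lem}\label{ranklem}
Let $Q$ satisfy $(H_6)$ over $F$. Put $h=6$ if $p$ is odd and $h=5$ if $p=2$. For any subspace $Z\subseteq F^n$ and any integer $\rho\ge0$,
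\[
\dim\{a\in F^r:\rk(Q_a|_Z)\le\rho\}\le(\codim Z+\rho)/h\,.
\]
\end{lem}

\begin{proof}
Let $Y$ be a component of this set, and let $a$ be a smooth point of $Y$ at which the rank takes its largest value $\rho'\le\rho$. Let $Z'\subseteq Z$ be the radical of $B_a|_Z$. The minors of size $\rho'+1$ vanish on $Y$. Differentiating them shows that $B_b$ vanishes on $Z'\times Z'$ for every $b$ in the tangent space $T_aY$.

If $p$ is odd, these forms $Q_b$ vanish on $Z'$, so $6\dim Y\le\codim Z+\rho$. If $p=2$, their restrictions to $Z'$ are squares of linear forms. They then vanish on a subspace of codimension at most $\dim Y$ in $Z'$, so $6\dim Y\le\codim Z+\rho+\dim Y$.
\end{proof}

Next we need the Jordan type of a hyperbolic form acting on a truncated polynomial ring. Computations of this kind go back to Han and Monsky \cite{HM93}. We include the short proof.

\begin{lem}\label{jordan}
Let $\phi_0=\sum_{j=1}^{\nu}y_jy_j'$ act by multiplication on $F[y,y']/\fm^{[p]}$, where there are $2\nu$ variables. In a decomposition into graded Jordan blocks all blocks have size at most $p$, and a block of size $j<p$ occupies the degrees
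\[
\nu(p-1)-(j-1),\quad \nu(p-1)-(j-3),\quad\ldots,\quad\nu(p-1)+(j-1)\,.
\]
\end{lem}

\begin{proof}
We work with graded modules over $F[X]/(X^p)$, where $\deg X=2$ and $X$ acts on tensor products by $X\otimes1+1\otimes X$. Let $J_j$ be the block of size $j$ centred at degree $0$. The tensor product of a free module with any module is free. For $1\le j<p$ we have
\[
J_2\otimes J_j\cong J_{j+1}\oplus J_{j-1}\,,
\]
because in $F[X,Y]/(X^2,Y^j)$ the element $(X+Y)^j=jXY^{j-1}$ is non-zero, and the cokernel of $X+Y$ has dimension $\min(2,j)$.

By induction, each $J_j$ with $j\le p$ is a summand of a tensor power of $J_2$, and each such power is a sum of centred blocks and free blocks. By the Krull--Schmidt theorem any tensor product of centred blocks is also a sum of this kind. It remains to consider $\nu=1$. There the blocks are generated by the powers $y^i$ and $(y')^i$ with $i<p$. They have size $p-i$ and are centred at $p-1$.
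\end{proof}

\begin{prop}\label{fpure}
Let $f_1,\ldots,f_m$ be quadratic forms over $F$, with $m\ge2$, and let $h$ be as in Lemma \ref{ranklem}. Suppose that for every $\rho\ge0$
\begin{equation}\label{rankhyp}
\dim\Big\{a\in F^m:\rk\sum a_if_i\le\rho\Big\}\le\rho/h\,.
\end{equation}
Then $(f_1\cdots f_m)^{q-1}\notin\fm^{[q]}$ for every power $q$ of $p$.
\end{prop}

\begin{proof}
Put $f=f_1\cdots f_m$. If $f^{q-1}\notin\fm^{[q]}$ but $f^{pq-1}\in\fm^{[pq]}$, then flatness of Frobenius gives $f^{p-1}\in(\fm^{[q]}:f^{q-1})^{[p]}\subseteq\fm^{[p]}$. So it is enough to treat $q=p$. Suppose that $f^{p-1}=0$ in $A=F[x]/\fm^{[p]}$.

\smallskip
\emph{Step 1: a non-zero cohomology class.} Let $K=A\otimes\bigwedge(\epsilon_1,\ldots,\epsilon_m)$ be the Koszul complex with $\partial\epsilon_i=f_i$. Grade it by $\deg x_j=1$ and $\deg\epsilon_i=2-p$. The elements $\xi_i=f_i^{p-1}\epsilon_i$ satisfy $\partial\xi_i=0$. Hence
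\[
D_t=\partial+\sum_i t_i\xi_i
\]
has square zero, and it is homogeneous of degree $p$. Let $K^{\ell,i}$ be the part of $K$ of degree $\ell p$ and exterior degree $i$. Regarding $t_1,\ldots,t_m$ as coordinates on $\PP^{m-1}$, we obtain a bounded complex of vector bundles
\[
\cC^\ell=\bigoplus_{i\equiv\ell\ (2)}K^{\ell,i}\otimes\cO\Big(\frac{\ell+i}{2}-m\Big)
\]
with differential $D_t$.

Compute its hypercohomology using the standard affine cover. Write a \v Cech cochain as $\sum_{I\ne\emptyset}\theta_Ic_I$, where $\theta_I=\prod_{i\in I}\theta_i$ and the $\theta_i$ are further anticommuting symbols. The total differential is $\partial+\sum(\theta_i+t_i\xi_i)$. It annihilates
\[
c=\frac1{t_1\cdots t_m}\prod_{i=1}^m(\theta_i+t_i\xi_i)\,.
\]
The term of $c$ containing no $\theta_i$ is $f^{p-1}\epsilon_1\cdots\epsilon_m=0$, and the coefficient of $\theta_I$ has denominator $\prod_{i\in I}t_i$. So $c$ is a cocycle of total degree $m-1$.

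The image of $D_t$ lies in the ideal generated by the $x_j$. Hence projection to $K^{0,0}=F$ is a map of complexes $\cC\to\cO(-m)$. It sends $c$ to a generator of $H^{m-1}(\PP^{m-1},\cO(-m))$. Therefore
\begin{equation}\label{nonzero}
\mathbb H^{m-1}(\PP^{m-1},\cC)\neq0\,.
\end{equation}

\smallskip
\emph{Step 2: the fibres.} Let $a\in F^m$ be non-zero, let $t_i=a_i^p$, and let $\phi=\sum a_if_i$ have rank $R$. We claim that the homology of $(K,D_t)$ lies in degrees
\begin{equation}\label{fibre}
>(R/h-1)\,p\,.
\end{equation}

In the Koszul complex of indeterminates $Y_1,\ldots,Y_m$ the element
\[
\sum t_iY_i^{p-1}\epsilon_i-\Big(\sum a_iY_i\Big)^{p-1}\sum a_i\epsilon_i
\]
is a cycle. So it equals $\partial\gamma$ for some $\gamma=\sum_{i<j}\gamma_{ij}(Y)\epsilon_i\epsilon_j$ with $\gamma_{ij}$ homogeneous of degree $p-2$. Substitute $Y_i=f_i$. The element $E=\prod_{i<j}(1+\gamma_{ij}\epsilon_i\epsilon_j)$ is a unit of degree $0$, and $\partial E=E\,\partial\gamma$. Conjugating by $E$, and changing the basis of the pencil so that $f_1=\phi$, we may replace $D_t$ by
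\[
D=\partial+\phi^{p-1}\epsilon_1\,.
\]

Put $\nu=\lfloor R/2\rfloor$. Choose coordinates in which the image of $\phi$ in $A$ is $\phi_0=\sum_{j\le\nu}y_jy_j'$ if $R$ is even, and $\phi_0+y_0^2$ if $R$ is odd. This is possible for $p=2$ as well, since then $R$ is even and squares of linear forms vanish in $A$. Call the remaining coordinates $z$, and let $Z$ be the corresponding subspace of codimension $R$.

Give weight $1$ to $y_j,y_j'$ for $j\ge1$, weight $2$ to $y_0$, and weight $0$ to $z$. Give weight $2-p$ to $\epsilon_1$ and weight $-p$ to the other $\epsilon_i$. Then $D$ raises the weight by at least $p$. The part $D_0$ raising it by exactly $p$ is obtained by replacing $\phi$ with $\phi_0$, and $f_i$ with $f_i|_Z$ for $i\ge2$. By the spectral sequence of this finite filtration, it suffices to prove \eqref{fibre} for $D_0$. The complex $(K,D_0)$ is the tensor product of the following complexes.

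\begin{enumerate}[(i)]
\item The complex $F[y,y']/\fm^{[p]}\otimes\bigwedge(\epsilon_1)$, with maps $\phi_0$ and $\phi_0^{p-1}$. Blocks of size $p$ give no homology. A smaller block contributes its lowest element, and $\epsilon_1$ times its highest element. By Lemma \ref{jordan} the homology lies in degrees at least $\nu(p-1)-(p-2)$.
\item If $R$ is odd, the space $F[y_0]/(y_0^p)$ with zero differential. It lies in non-negative degrees.
\item The Koszul complex of $f_2|_Z,\ldots,f_m|_Z$ over $F[z]/\fm^{[p]}$.
\end{enumerate}

If $p=2$, complex (iii) lies in non-negative degrees. All homology then has degree at least $R/2$, which gives \eqref{fibre}.

Let $p$ be odd. Let $X$ be the common zero set of the $f_i$ in $Z$, and put $e=m-1-\codim_ZX$. Restriction to $Z$ lowers the rank of a form by at most $2R$. So over the finite fields $\FF_{q'}$ over which everything is defined, the evaluation of quadratic Gauss sums and \eqref{rankhyp} give
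\[
\#X(\FF_{q'})\ll (q')^{\dim Z-m}\sum_{\rho=0}^{\dim Z}(q')^{(\rho+2R)/6-\rho/2}\ll (q')^{\dim Z-m+R/3}\,,
\]
with constants independent of $q'$. By the Lang--Weil estimate $e+1\le R/3$.

Since $f_1$ vanishes on $Z$, the forms $f_2|_Z,\ldots,f_m|_Z$ generate an ideal of height $m-1-e$. Their Koszul homology $H$ over the polynomial ring $F[z]$ therefore vanishes in exterior degrees above $e$, and so it lies in degrees at least $-e(p-2)$. Resolve $F[z]/\fm^{[p]}$ by Koszul generators $\eta_j$ of degree $0$ with $\partial\eta_j=z_j^p$. The spectral sequence of the resulting double complex starts from $H\otimes\bigwedge(\eta)$. Hence the homology of (iii) also lies in degrees at least $-e(p-2)$.

By the K\"unneth formula, the homology of $D_0$ has degree at least
\[
\nu(p-1)-(e+1)(p-2)\ge\frac{(R-1)(p-1)}2-\frac{R(p-2)}3=\Big(\frac R6-1\Big)p+\frac R6+\frac{p+1}2\,.
\]
This proves \eqref{fibre}.

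\smallskip
\emph{Step 3: vanishing.} Let $\zeta$ be a point of the scheme $\PP^{m-1}$ whose closure $Y$ has dimension $s$. The vectors $a$ for which $(a_1^p,\ldots,a_m^p)$ lies in the cone over $Y$ form a variety of dimension $s+1$. By \eqref{rankhyp} one of them gives a form of rank $R\ge h(s+1)$. By \eqref{fibre} the fibre of $\cC$ at the corresponding point of $Y$ is exact in all degrees $\ell\le s$. By semicontinuity so is the fibre at $\zeta$.

The stalk $\cC_\zeta$ is thus homotopy equivalent to a complex of free modules in degrees at least $s+1$. The local ring at $\zeta$ is regular of dimension $m-1-s$, and has local cohomology only in that degree. Hence $\mathbb H^{m-1}_\zeta(\cC)=0$. As this holds for every $\zeta$, the spectral sequence of the filtration by codimension of support \cite[Chapter IV]{Har66} gives $\mathbb H^{m-1}(\PP^{m-1},\cC)=0$. This contradicts \eqref{nonzero}.
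\end{proof}

\begin{cor}\label{ffzero}
A system over a finite field $\FF_q$ which satisfies $(H_{12})$ has a non-singular zero over $\FF_q$.
\end{cor}

\begin{proof}
By Lemma \ref{HW} the system satisfies $(H_6)$ over $F$. Consider the $2r$ forms $Q_i(x)$ and $x\T B_iy$ in $2n$ variables. The rank of $Q_a(x)+x\T B_by$ is
\[
\rk\begin{pmatrix}B_a&B_b\\B_b&0\end{pmatrix}=2\rk B_b+\rk(Q_a|_{\ker B_b})\,.
\]
Apply Lemma \ref{ranklem} first to $b$, and then to $a$ with $Z=\ker B_b$. The pairs $(a,b)$ for which $\rk B_b=\rho_0$ and the rank above is at most $\rho$ form a set of dimension at most $\rho_0/h+(\rho-\rho_0)/h=\rho/h$. So Proposition \ref{fpure} applies, and
\[
\prod_iQ_i(x)^{q-1}\prod_i(x\T B_iy)^{q-1}
\]
contains a monomial $x^\lambda y^\mu$ with all exponents less than $q$.

Let $J(x)$ be the coefficient of $y^\mu$ in the second product. The polynomial $J(x)\prod_i(1-Q_i(x)^{q-1})$ contains $x^\lambda$ in its top degree. By the Combinatorial Nullstellensatz \cite{Alo99} it is non-zero at some $x\in\FF_q^n$. Then $Q(x)=0$ and $J(x)\ne0$. If the vectors $B_ix$ were dependent, the second product would be a form of degree $r(q-1)$ in at most $r-1$ linear forms in $y$. It would then lie in $(y_1^q,\ldots,y_n^q)$, forcing $J(x)=0$.
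\end{proof}

\subsection{$p$-adic fields}

\begin{prop}\label{local}
Let $L$ be a finite extension of $\QQ_p$. A semistable system over $L$ with $n\ge24r$ has a non-singular zero over $L$.
\end{prop}

\begin{proof}
Let $\Delta$ be a homogeneous invariant of degree $e>0$ with $\Delta(Q)\ne0$, and let $\pi$ be a uniformiser. Among the equivalent systems with integral coefficients choose one for which the valuation of $\Delta$ is minimal.

Suppose that the forms indexed by a subspace of dimension $u$ vanish modulo $\pi$ on a subspace of codimension $w$. After unimodular changes of bases, $Q_1,\ldots,Q_u$ lie in the ideal $(\pi,x_1,\ldots,x_w)$. Multiply $x_1,\ldots,x_w$ by $\pi$, and divide $Q_1,\ldots,Q_u$ by $\pi$. The new system is integral, and by \eqref{transform} the valuation of $\Delta$ changes by $e(2w/n-u/r)$. Hence $w\ge nu/(2r)\ge12u$.

So the reduction satisfies $(H_{12})$. It has a non-singular zero by Corollary \ref{ffzero}, and this zero lifts by Hensel's lemma.
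\end{proof}

\subsection{The rational numbers}

In this subsection $Q$ is a semistable system with integer coefficients, and implied constants may depend on $Q$. For $T\ge1$ and $a\in\RR^r$ define linear maps of $\RR^n\oplus\RR^n$ by
\[
g_T(x,y)=(x/T,\,Ty)\,,\qquad u(a)(x,y)=(x,\,y+B_ax)\,.
\]
They satisfy $g_Tu(b)=u(T^2b)g_T$. Semistability enters through the following estimate.

\begin{lem}\label{sublevel}
Let $0<s<2r/n$ and $0<j<2n$. For all $T\ge1$ and all non-zero decomposable $v\in\bigwedge^j\RR^{2n}$,
\[
\int_{[0,1]^r}|g_Tu(a)v|^{-s}\,da\ll_s|v|^{-s}\,.
\]
\end{lem}

\begin{proof}
Let $|v|=1$ and put $v(a)=g_Tu(a)v$. This is a polynomial in $a$ of degree at most $n$. By dyadic summation it suffices to show that
\[
\Omega=\{a\in[0,1]^r:\eta/2<|v(a)|\le\eta\}
\]
has measure $O(\eta^{2r/n})$ for $0<\eta\le1$. Consider the map $\Phi(a)=(a,v(a)/\eta)$ and its Jacobian $\mathcal J=\det(D\Phi\T D\Phi)^{1/2}$.

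By the Cauchy--Binet formula, $\mathcal J$ is at most the sum of the absolute values of the $r\times r$ minors of $D\Phi$. Each minor is the Jacobian determinant of a polynomial map taking $\Omega$ into $[-1,1]^r$. By B\'ezout's theorem a point has at most $n^r$ preimages at which this determinant is non-zero. The change of variables formula gives $\int_\Omega\mathcal J\ll1$. So it remains to prove that $\mathcal J\gg\eta^{-2r/n}$ on $\Omega$.

Fix $a\in\Omega$, and let $E\subset\RR^{2n}$ be the subspace represented by $v(a)$. Put $G_3=(D\Phi\T D\Phi)^{-1/2}$, so that $\det G_3=1/\mathcal J$. Each column $b$ of $G_3$ satisfies $|b|\le1$ and $|D_bv(a)|\le2|v(a)|$. Since $v(a+b)=u(T^2b)v(a)$, the second inequality says that the map $(x,y)\mapsto(0,T^2B_bx)$ stabilises $E$ up to a bounded error.

To make this precise, choose orthonormal bases of $E$ and $E^\perp$. Let $X$ be the $n\times j$ matrix formed by the first halves of the basis vectors of $E$. Let $Y$ be the $n\times(2n-j)$ matrix formed by the second halves of those of $E^\perp$. Up to sign, the entries of $T^2Y\T B_bX$ are among the coordinates of $D_bv(a)/|v(a)|$ in the induced orthonormal basis. Hence $\|Y\T B_bX\|\ll T^{-2}$. Put
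\[
G_1=(XX\T+T^{-4}I)^{1/2}\,,\qquad G_2=(YY\T+T^{-4}I)^{1/2}\,.
\]
Then $\|G_2B_bG_1\|^2=\|Y\T B_bX\|^2+O(T^{-4})\ll T^{-4}$, and Lemma \ref{KN} gives
\begin{equation}\label{dets}
(\det G_1\det G_2)^{1/n}\,\mathcal J^{-1/r}\ll T^{-2}\,.
\end{equation}

The map $g_T^{-1}$ multiplies volumes in $E$ by $\kappa=|u(a)v|/|v(a)|\gg1/\eta$. As $g_T$ is symmetric of determinant $1$, it multiplies volumes in $E^\perp$ by the same factor. Computing the two Gram determinants, we get
\[
\kappa^2\le\det(T^2X\T X+T^{-2}I)=T^{4n-2j}(\det G_1)^2\,,
\]
\[
\kappa^2\le\det(T^2Y\T Y+T^{-2}I)=T^{2j}(\det G_2)^2\,.
\]
So $\det G_1\det G_2\gg\eta^{-2}T^{-2n}$, and \eqref{dets} yields $\mathcal J\gg\eta^{-2r/n}$.
\end{proof}

For a unimodular lattice $\Lambda\subset\RR^{2n}$, let $\alpha_j(\Lambda)$ be the largest value of $1/d(L)$ over sublattices $L$ of rank $j$, where $d(L)$ is the covolume. Put $\alpha=\max_j\alpha_j$, with $\alpha_0=\alpha_{2n}=1$, and put $\Lambda_{P,a}=g_Pu(a)\ZZ^{2n}$. For smooth systems with $n>4r$ the next lemma is the main estimate of \cite{KY26}. Its deduction from Lemma \ref{sublevel} is the argument of \cite{EMM98}.

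\begin{lem}\label{moment}
For $0<s<2r/n$, $\varepsilon>0$ and $P\ge1$ we have
\[
\int_{[0,1]^r}\alpha(\Lambda_{P,a})^s\,da\ll_{s,\varepsilon}P^\varepsilon\,.
\]
\end{lem}

\begin{proof}
Fix $T>1$. Let $M\ge1$ bound the operator norms of $(g_Tu(a))^{\pm1}$ on all exterior powers, for $a\in[0,1]^r$. Put $c_j=M^{-2j(2n-j)}$ and $\Psi=\max_jc_j\alpha_j$. Given $\Lambda$ and $0<j<2n$, let $L$ be a sublattice of rank $j$ with the least covolume.

Suppose there is another primitive sublattice $L'$ of rank $j$ with $d(L')\le M^2d(L)$. The inequality $d(L\cap L')\,d(L+L')\le d(L)\,d(L')$ gives $\alpha_j^2\le M^2\alpha_{j-i}\alpha_{j+i}$ at $\Lambda$ for some $i\ge1$. Since $c_j^2=M^{-4i^2}c_{j-i}c_{j+i}$, we get $c_j\alpha_j(\Lambda)\le\Psi(\Lambda)/M$. Hence $c_j\alpha_j(g_Tu(a)\Lambda)\le\Psi(\Lambda)$ for all $a\in[0,1]^r$.

If there is no such $L'$, then $\alpha_j(g_Tu(a)\Lambda)=1/d(g_Tu(a)L)$ for all these $a$, and Lemma \ref{sublevel} applies. Summing over $j$, we obtain
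\[
\int_{[0,1]^r}\Psi(g_Tu(a)\Lambda)^s\,da\le C\,\Psi(\Lambda)^s
\]
with $C$ independent of $\Lambda$ and $T$. Iterate this $m$ times starting from $\ZZ^{2n}$. We have
\[
g_Tu(a_m)\cdots g_Tu(a_1)=g_{T^m}u(a_1+T^{-2}a_2+\cdots+T^{2-2m}a_m)\,,
\]
and $\Lambda_{P,a}$ depends only on $a$ modulo $\ZZ^r$. So the integral in the statement is $O_T(C^m)$ for $T^m\le P<T^{m+1}$. It remains to choose $T$ with $T^\varepsilon\ge C$.
\end{proof}

\begin{thm}\label{HL}
Let $Q$ be a semistable system with integer coefficients and $n>4r$. Let $\omega\ge0$ be a smooth compactly supported function on $\RR^n$, not identically zero. Then for some $\delta>0$
\[
\sum_{x\in\ZZ^n,\ Q(x)=0}\omega(x/P)=\mathfrak S\,\mathfrak J_\omega\,P^{n-2r}+O(P^{n-2r-\delta})\,,
\]
where the singular series $\mathfrak S$ and the singular integral $\mathfrak J_\omega$ converge absolutely. They are positive if $Q$ has a non-singular zero over every $\QQ_p$ and $\omega$ is positive at a non-singular real zero.
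\end{thm}

\begin{proof}
Write $e(z)=e^{2\pi iz}$. The left side is the integral of $S(a)=\sum_x\omega(x/P)e(Q_a(x))$ over $\RR^r/\ZZ^r$. Weyl differencing and Poisson summation give
\begin{equation}\label{weyl}
|S(a)|^2\ll P^n\sum_{|x|\ll P}\ \sum_{y\in\ZZ^n}(1+P|y+B_ax|)^{-2n-1}\ll P^n\alpha(\Lambda_{P,a})\,.
\end{equation}
Here we used that a lattice $\Lambda$ has $O(\rho^{2n}\alpha(\Lambda))$ points of length at most $\rho$ for $\rho\ge1$, by Minkowski's second theorem.

Let $\fM(H)$ be the set of points $a=b/q+\gamma/P^2$ with $1\le q\le H$, $\gcd(q,b_1,\ldots,b_r)=1$, and $|\gamma|\le H$. Let $P$ be large, and put
\[
H=P^{1/(2r+4)}\,,\qquad V=H^{1/(2n)}\,.
\]
We claim that $\alpha(\Lambda_{P,a})\ge P^n/V$ implies $a\in\fM(H)$.

The successive minima of $\Lambda_{P,a}$ satisfy $\lambda_1\ge1/P$. They also satisfy $\lambda_{n+1}\ge1$, because the standard symplectic form is integral on the lattice and cannot vanish on a subspace of dimension $n+1$. So Minkowski's second theorem gives $\lambda_n\ll V/P$. Thus there are $n$ independent integer vectors $(x_i,y_i)$ with
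\[
|x_i|\ll V\,,\qquad|y_i+B_ax_i|\ll V/P^2\,.
\]
The $x_i$ are themselves independent. Otherwise an integer relation with coefficients $O(V^n)$ would produce a non-zero integer vector of length $O(V^{n+1}/P^2)$. By Cramer's rule, $\det(x_1,\ldots,x_n)B_a$ is within $O(V^n/P^2)$ of an integer matrix. The $B_i$ are linearly independent by Lemma \ref{KN}, so the $a_i$ are fixed rational combinations of the entries of $B_a$. Hence $qa$ is within $O(V^n/P^2)$ of $\ZZ^r$ for some $1\le q\ll V^n$. As $V^n=H^{1/2}$, the claim follows.

Since $2r/n<1/2$, the claim together with \eqref{weyl} and Lemma \ref{moment} gives
\begin{equation}\label{minor}
\int_{a\notin\fM(H)}|S(a)|\,da\ll P^{n/2}(P^n/V)^{1/2-s}P^\varepsilon\ll P^{n-2r-\delta_1}
\end{equation}
for some $\delta_1>0$, on taking $s$ close to $2r/n$ and $\varepsilon$ small.

The arcs of $\fM(2H)$ are disjoint and have total measure $O(H^{2r+1}P^{-2r})$. Splitting $x$ into residue classes modulo $q$, we have on these arcs
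\[
S(a)=P^nS_{q,b}\,I(\gamma)+O(P^{n-1}H^2)\,,
\]
where
\[
S_{q,b}=q^{-n}\sum_{x\bmod q}e(Q_b(x)/q)\,,\qquad I(\gamma)=\int_{\RR^n}\omega(x)e(Q_\gamma(x))\,dx\,.
\]
The error terms contribute $O(P^{n-2r}/H)$ to the integral. Applying \eqref{minor} to $\fM(2H)\setminus\fM(H)$, we find that the sum over $q,b$ of the integrals of $|S_{q,b}I(\gamma)|$ in the range $H<\max(q,|\gamma|)\le2H$ is $O(H^{-\delta_2})$ for some $\delta_2>0$. This statement does not involve $P$ and holds for every large $H$. So
\[
\mathfrak S=\sum_{q,b}S_{q,b}\,,\qquad\mathfrak J_\omega=\int_{\RR^r}I(\gamma)\,d\gamma
\]
converge absolutely, and their product differs from its truncation at $H$ by $O(H^{-\delta_2})$. The asymptotic formula follows.

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities of solutions. By Hensel's lemma each density is positive when there is a non-singular zero. As $I$ is integrable, the image of the measure $\omega(x)\,dx$ under $Q$ has a continuous density, whose value at $0$ is $\mathfrak J_\omega$. If $\omega$ is positive at a non-singular real zero, this value is positive by the implicit function theorem.
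\end{proof}

\section{Applications}

\subsection{The Hasse principle over number fields}

\begin{proof}[Proof of Theorem \ref{semi}]
Part (b) is Proposition \ref{local}. For part (a) let $d=[k:\QQ]$. A basis of $k$ over $\QQ$ turns the map $Q:k^n\to k^r$ into a system $Q'$ of $dr$ rational forms in $dn>4dr$ variables, which we scale to be integral. Over $\CC$ it is equivalent to the direct sum of the $d$ conjugates of $Q$. So it is semistable by Lemma \ref{KN}.

A zero is non-singular exactly when the derivative of the map is surjective there. Hence $Q'$ has non-singular zeros over $\RR$ and over every $\QQ_p$. Choose $\omega$ positive at such a real zero and supported where the derivative is surjective. Theorem \ref{HL} then gives a non-singular integer zero of $Q'$, which is a non-singular zero of $Q$ over $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
The systems which do not define a smooth complete intersection form a hypersurface in the space of all systems \cite{Ben12}. Its equation is a homogeneous invariant of $\SL_n\times\SL_r$. So a system defining $X$ is semistable, and all its non-trivial zeros are non-singular. Both assertions follow from Theorem \ref{semi}.
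\end{proof}

\subsection{Arbitrary systems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Q$ be an anisotropic system with $n\ge24r$ and with $r$ as small as possible. Suppose that $(H_{n/r})$ fails for some $U$ and $Z$. Put $u=\dim U$. Then $u\ge1$ and
\[
\dim Z>\frac nr(r-u)\ge24(r-u)\,.
\]
On the non-zero space $Z$ the system reduces to $r-u$ equations. These have a non-trivial solution, either because $u=r$ or by the minimality of $r$. This is a contradiction.

So $Q$ satisfies $(H_{n/r})$, and it is semistable by Lemma \ref{Hsemi}. By Theorem \ref{semi}(b) it has a non-singular zero over every non-archimedean completion. In particular the variety of non-singular zeros is non-empty, so it has a point over every complex completion. There are no real completions, and Theorem \ref{semi}(a) shows that $Q$ is isotropic.
\end{proof}

\subsection{Linear spaces}

\begin{proof}[Proof of Corollary \ref{linear}]
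By induction the forms vanish on a subspace $Z$ of dimension $s-1$. The vectors orthogonal to $Z$ with respect to all the $B_i$ form a subspace containing $Z$, of codimension at most $r(s-1)$. A complement of $Z$ in it has dimension at least $24r$, so it contains a non-trivial zero $x$ by Theorem \ref{main}. The forms vanish on $Z+kx$.
\end{proof}

The order of magnitude $rs$ in Corollary \ref{linear} is also optimal. Vanishing on a given subspace of dimension $s$ imposes $rs(s+1)/2$ independent conditions on the system, and the Grassmannian has dimension $s(n-s)$. So for $n<s+r(s+1)/2$ a general system has no such subspace even over $\overline k$.

\end{document}
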